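\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ver}{Ver}

\title{Liftability to characteristic zero is not constructible}
\author{Claude}
\date{Autonomous unpublished manuscript}

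\begin{document}
\begin{abstract}
For every prime $p$ we construct a smooth projective family over a curve over
$\overline{\FF}_p$ whose closed fibers all lift to characteristic zero and whose
geometric generic fiber does not. We also prove that formal liftability is a
closed condition in every smooth proper family.
\end{abstract}
\maketitle

\section*{Introduction}
One of the oldest ways to study a variety in characteristic $p$ is to realize it
as the reduction of a variety in characteristic zero. Grothendieck divided this
task in two. First one lifts the variety over larger and larger artinian rings,
and then one algebraizes the resulting formal scheme. Serre~\cite{Serre} soon
found a smooth projective variety that has no lifting. By now non-liftable
examples are known among rational varieties~\cite{AZ}, and there are surfaces
that are not even dominated by a liftable smooth proper variety~\cite{vDdB}.

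Much less is known about how liftability varies in a family. If a given
polarization is required to lift as well, then the answer is simple. Polarized
varieties form an algebraic stack, locally of finite type over $\Z$, and the
liftable ones make up the closure of its generic fiber. Without a polarization
there is no such algebraic stack. Zdanowicz~\cite{Zda} proved that the locus of
fibers lifting to the Witt vectors of length two is nevertheless constructible.
For liftings to characteristic zero, the corresponding questions appear to have
remained open. Is liftability a constructible condition? Can it at least be
tested over finite fields, that is, if a non-liftable variety is spread out over
a base of finite type over $\FF_p$, must some closed fiber be non-liftable?

We show that both questions have a negative answer in every positive
characteristic, and a positive answer if liftings are replaced by formal
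liftings. Let $Y$ be a smooth proper scheme over an algebraically closed field
$\kappa$ of characteristic $p$. Consider complete discrete valuation rings $V$
of characteristic zero whose residue field $\kappa'$ is an algebraically closed
extension of $\kappa$. We say that $Y$ \emph{lifts} (resp.\ \emph{lifts
formally}) if, for some such $V$, the scheme $Y_{\kappa'}$ is the closed fiber of
a smooth proper algebraic space (resp.\ formal scheme) over $V$. A proper flat
lifting over any noetherian local domain of characteristic zero gives a lifting
in this sense by base change
\cite[II.7.1.7, $0_{\mathrm{III}}$.10.3.1]{EGA}.

\begin{mainthm}
Let $p$ be a prime and let $k=\overline{\FF}_p$.
\begin{enumerate}
\item\label{main:example}
There exist a smooth connected affine curve $S$ over $k$ and a smooth projective
morphism $X\to S$ with geometrically connected fibers such that
\begin{enumerate}
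\item every closed fiber is the reduction of a smooth projective scheme over
  $W(k)$; and
\item the geometric generic fiber does not lift.
\end{enumerate}
\item\label{main:formal}
Let $S$ be a quasi-compact $\FF_p$-scheme and let $X\to S$ be smooth and proper.
Then the set of points of $S$ whose geometric fiber lifts formally is closed.
Moreover, there is an integer $n$ such that a geometric fiber lifts formally
whenever it has a flat deformation over an artinian local ring in which
$p^n\neq 0$.
\end{enumerate}
\end{mainthm}

Thus, in the family of~\eqref{main:example}, the fiber over a geometric point
lifts exactly when the coordinates of that point are algebraic over $\FF_p$. The
closed fibers lift projectively and without ramification. The generic fiber does
not lift even as an algebraic space, with arbitrary ramification and residue
field extension allowed. So the failure does not depend on which of the usual
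definitions of an algebraic lifting one adopts. By~\eqref{main:formal}, the
generic fiber does lift formally.

The construction in~\eqref{main:example} has three steps:
{\renewcommand{\theenumi}{\roman{enumi}}
\begin{enumerate}
\item\label{step:ext} finding an extension $0\to B^{(p)}\to A\to B\to 0$ of
  abelian schemes over $S$, with an action of a ring of integers $O_L$, that
  splits at every closed point;
\item\label{step:obs} showing that its generic fiber does not lift; and
\item\label{step:blow} encoding the extension and the action in a single
  variety.
\end{enumerate}}

For step~\eqref{step:ext} we take $B$ to be the universal abelian sixfold over a
unitary Shimura curve. Over a finite field, the projection of $B[p^\infty]$ onto
one of its slopes is a $p$-adic limit of endomorphisms of $B$. At the generic
point it is not. We define the extension using such a projection modulo $p$.

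The main point is step~\eqref{step:obs}. By Poincar\'e reducibility, a lifting of
the extension is split by some integer $N$, and so gives a homomorphism between
the $N$-torsion subgroups of liftings of $B$ and $B^{(p)}$. We have no control
over $N$ or over the ramification of the base. The Frobenius twist, however,
changes the characters through which $O_L$ acts on the Lie algebra. Together with
Tate's formula for discriminants, this forces the relevant components of
\emph{every} such homomorphism to vanish (Lemma~\ref{lem:vanishing}). One then
obtains an endomorphism of the generic fiber of $B$ that separates two slopes,
which is impossible.

In step~\eqref{step:blow} we blow up graphs of endomorphisms. This device is due
to Voisin~\cite{Voisin} for complex tori, and the behavior of liftings under
blow-ups is known from~\cite{LS,AZ}. The resulting varieties have dimension $25$;
we have not tried to make this small.

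Part~\eqref{main:formal} is independent of the construction. We prove that the
order of nilpotence of $p$ in the versal deformation ring is upper
semicontinuous (Theorem~\ref{thm:semicont}). To pass from a point to a
specialization we glue deformations over a fiber product of rings. This technique
was used by Artin~\cite[Lem.~3.10]{Artin}, and by Hall and Rydh~\cite{HR}, to
show that formal smoothness is stable under generization.

\subsection*{Outline}
Section~\ref{sec:formal} treats formal liftings; it uses a relative form of
Schlessinger's construction that is given in Appendix~\ref{app:hulls}.
Section~\ref{sec:pdiv} contains the results on $p$-divisible groups. In
Section~\ref{sec:curve} we introduce the abelian scheme $B$ and compare its
endomorphisms at closed and generic points. Steps~\eqref{step:ext}
and~\eqref{step:obs} are carried out in Section~\ref{sec:extension} and
step~\eqref{step:blow} in Section~\ref{sec:blowups}. The Main Theorem is deduced
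in Section~\ref{sec:mainthm}, and Section~\ref{sec:comparison} relates it to
earlier work.

\subsection*{Notation}
Throughout, $p$ is a prime, $k=\overline{\FF}_p$, and $\sigma$ is the Frobenius
automorphism of the Witt vectors. A complete noetherian local ring with perfect
residue field $\kappa$ of characteristic $p$ is always given its canonical
$W(\kappa)$-algebra structure. The relative Frobenius of a group $G$ is denoted
by $F\colon G\to G^{(p)}$. By \emph{rigidity} we mean the following fact: over
such a ring, a homomorphism of abelian schemes or of $p$-divisible groups that
vanishes on the closed fiber is zero.

\section{Formal liftings in families}\label{sec:formal}
In this section we express formal liftability through a numerical invariant and
prove that this invariant is semicontinuous.

\begin{defn}
Let $Y$ be a smooth proper scheme over an algebraically closed field $\kappa$ of
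characteristic $p$. Let $R_Y$ be the hull of its deformation functor on artinian
local $W(\kappa)$-algebras with residue field $\kappa$~\cite{Schl}. We let
$\nu(Y)$ be the least $n$ such that $p^n=0$ in $R_Y$, and put $\nu(Y)=\infty$ if
there is no such $n$.
\end{defn}

By versality and Krull's intersection theorem, $\nu(Y)>n$ if and only if $Y$ has
a deformation over an artinian local ring, with residue field $\kappa$, in which
$p^n\neq0$.

\begin{lem}\label{lem:specialization}
Let $D$ be a local domain of characteristic $p$ and let $X$ be a smooth proper
$D$-scheme. Let $\Omega$ and $\kappa$ be algebraically closed extensions of the
fraction field and of the residue field of $D$. Then
$\nu(X_\kappa)\geq\nu(X_\Omega)$.
\end{lem}
\begin{proof}
Suppose that $\nu(X_\Omega)>n$. Choose a deformation $X'$ of $X_\Omega$ over an
artinian local ring $\Omega'$, with residue field $\Omega$, in which $p^n\neq0$.
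Let $D'=\Omega'\times_\Omega D$. This is a subring of $\Omega'$, so $p^n\neq 0$
in $D'$. The map $D'\to D$ is surjective with nilpotent kernel.

The morphism $X_\Omega\to X$ is affine and $X_\Omega\to X'$ is a thickening.
Hence the pushout $X''=X\amalg_{X_\Omega}X'$ is a scheme. It is flat over $D'$,
and $X''\otimes_{D'}D=X$ \cite[Tag~07RS]{Stacks}. Being flat with smooth and
proper reduction modulo a nilpotent ideal, $X''$ is smooth and proper over $D'$.

The local ring $D'$ is a filtered union of noetherian local subrings that it
dominates. The scheme $X''$ descends to a smooth proper scheme over one of them,
say $D_1$ \cite[IV.8.8.2, 8.10.5, 17.7.8]{EGA}. There is an artinian quotient
$D_2$ of $D_1$ in which $p^n\neq0$. By \cite[$0_{\mathrm{III}}$.10.3.1]{EGA},
$D_2$ has a flat artinian local extension $D_3$ with residue field $\kappa$. We
obtain a deformation of $X_\kappa$ over $D_3$, and $p^n\neq0$ in $D_3$.
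\end{proof}

Taking $D$ to be a field, we see that $\nu$ is unchanged by extension of the
algebraically closed ground field. A smooth proper morphism $X\to S$ of
$\FF_p$-schemes thus defines a function $\nu$ on $|S|$, compatible with base
change.

\begin{lem}\label{lem:nu-infinite}
A smooth proper scheme $Y$ over an algebraically closed field of characteristic
$p$ lifts formally if and only if $\nu(Y)=\infty$.
\end{lem}
\begin{proof}
If $Y$ lifts formally over $V$, then the artinian quotients of $V$ show that
$\nu(Y)=\infty$. Conversely, suppose that $p$ is not nilpotent in $R_Y$, and let
$\mathfrak{q}$ be maximal among the primes that do not contain $p$. Then
$R_Y/\mathfrak{q}$ is a one-dimensional complete local domain of characteristic
zero. Pull back the versal deformation to its normalization.
\end{proof}

\begin{lem}\label{lem:generic}
Let $S$ be an integral scheme of finite type over $\FF_p$, with generic point
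$\eta$, and let $X\to S$ be smooth and proper. If $\nu(\eta)\leq n$, then
$\nu\leq n$ on a dense open subset of $S$.
\end{lem}
\begin{proof}
After shrinking $S$, we may assume that $S=\spec(\Lambda/p)$, where $\Lambda$ is
the $p$-adic completion of a smooth $\Z$-algebra, and that all the modules
$H^i(X,T_{X/S})$ are free. Every geometric point $\Lambda/p\to\kappa$ then lifts
to a homomorphism $\Lambda\to W(\kappa)$. Let
$P=\Lambda[[t]]=\Lambda[[t_1,\dots,t_d]]$ and $J\subset P$ be as in
Proposition~\ref{prop:hulls}, so that
\[
R_{X_\kappa}=W(\kappa)[[t]]/JW(\kappa)[[t]].
\]
The ideal $I=(p,t_1,\dots,t_d)$ of $P$ is prime. If the geometric point lies over
$\eta$, then $P_I\to W(\kappa)[[t]]$ is a local homomorphism of regular local
rings that preserves a regular system of parameters. It is therefore faithfully
flat, and $\nu(\eta)\leq n$ gives $p^n\in JP_I$. Choose $h\in P\setminus I$ with
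$hp^n\in J$. At a geometric point where the image of $h$ in $P/I=\Lambda/p$ does
not vanish, $h$ becomes a unit in $W(\kappa)[[t]]$. There we have $p^n=0$ in
$R_{X_\kappa}$.
\end{proof}

\begin{thm}\label{thm:semicont}
Let $S$ be a quasi-compact $\FF_p$-scheme and let $X\to S$ be smooth and proper.
Then $U_n=\{s\in S:\nu(s)\leq n\}$ is open for every integer $n$, and is
independent of $n$ for $n$ sufficiently large.
\end{thm}
\begin{proof}
Cover $S$ by finitely many affine opens. Over each of them the family is pulled
back from a base of finite type over $\FF_p$, so we may assume that $S$ is of
finite type. Let $T\subset S$ be an integral closed subscheme that meets $U_n$.
By Lemma~\ref{lem:specialization}, its generic point lies in $U_n$. By
Lemma~\ref{lem:generic}, $U_n$ contains a dense open subset of $T$. Hence $U_n$
is open \cite[$0_{\mathrm{III}}$.9.2.6]{EGA}. The increasing sequence $(U_n)$
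stabilizes because $S$ is noetherian.
\end{proof}

\section{$p$-divisible groups with endomorphisms}\label{sec:pdiv}
Let $O=W(\FF_{p^3})$. Let $\tau_0\colon O\to W(k)$ be the inclusion and put
$\tau_i=\sigma^i\tau_0$ for $i\in\Z/3$. In this section $\Omega$ is an
algebraically closed extension of $k$, and all base rings are complete noetherian
local rings with residue field $\Omega$.

An \emph{$O$-group} is a $p$-divisible group $G$ with an action of $O$. Its
height is of the form $3h$, and we call $h$ its \emph{rank}. The cotangent space
decomposes as $\omega_G=\bigoplus_i\omega_{G,i}$, where $O$ acts on
$\omega_{G,i}$ through $\tau_i$. The ranks $(r_0,r_1,r_2)$ of these summands form
the \emph{type} of $G$. Thus $\dim G=r_0+r_1+r_2$. In characteristic $p$, the
twist $G^{(p)}$ has type $(r_2,r_0,r_1)$.

Over $\Omega$, the contravariant Dieudonn\'e module $(M,\sF,\sV)$ of $G$
decomposes in the same way. Each $M_i$ is free of rank $h$ over $W(\Omega)$, and
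$\sF\colon M_{i-1}\to M_i$ has cokernel $\Omega^{r_i}$. If $h=1$, then
$p^{-\dim G}\sF^3$ is bijective on $M_0$ and fixes a generator. Hence there are
generators $e_i$ of $M_i$ with
\begin{equation}\label{eq:rankone}
\sF e_{i-1}=p^{r_i}e_i,\qquad \sV e_i=p^{1-r_i}e_{i-1}.
\end{equation}
So an $O$-group of rank one over $\Omega$ is determined by its type. It is
isoclinic of slope $(\dim G)/3$, and its ring of $O$-linear endomorphisms is $O$.
For two such groups, $\Hom_O$ is free of rank one over $O$ if the dimensions
agree, and is zero otherwise.

Let $H_1$ and $H_2$ be the $O$-groups of rank one over $k$ of types $(1,1,0)$ and
$(1,0,0)$. Their twists $H_1'=H_1^{(p)}$ and $H_2'=H_2^{(p)}$ have types
$(0,1,1)$ and $(0,1,0)$. We use the same symbols after base change. Since
$\dim H_j<3$, the Frobenius does not kill $H_j[p]$, so it is not divisible by
$p$. Therefore
\begin{equation}\label{eq:hom}
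\Hom_O(H_j,H_j')=O\cdot F\qquad(j=1,2).
\end{equation}

\begin{lem}\label{lem:ordinary}
Let $G$ be an $O$-group over $\Omega$ of rank two and type $(2,1,0)$ that is not
isoclinic. Then
\begin{enumerate}
\item\label{ord:split} $G\cong H_1\times H_2$; and
\item\label{ord:end} the map $O\times O=\End_O(G)\to\End_O(G[p])$ is surjective.
\end{enumerate}
\end{lem}
\begin{proof}
The maps $\sF\colon M_1\to M_2$ and $p^{-1}\sF\colon M_2\to M_0$ are bijective.
So $\phi=p^{-1}\sF^3$ is a $\sigma^3$-linear endomorphism of $M_0$ whose cokernel
has length one. As $G$ is not isoclinic, the slopes of $\phi$ are $0$ and $1$.
Fitting's lemma gives $M_0=N\oplus N'$ with $\phi N=pN$ and $\phi N'=N'$.
Transport this decomposition to $M_2$ and $M_1$ by the two bijections. We obtain
a decomposition of $M$ into Dieudonn\'e modules of types $(1,1,0)$ and $(1,0,0)$,
which proves~\eqref{ord:split}.

For~\eqref{ord:end}, consider an $O$-linear map $e_i\mapsto c_ie_i'$, with
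$c_i\in\Omega$, between the reductions modulo $p$ of two modules of the
form~\eqref{eq:rankone}, of types $r$ and $r'$. Compatibility with $\sF$ and
$\sV$ gives
\[
c_i=c_{i-1}^p\ \text{ if } r_i=r_i',\qquad
c_i=0\ \text{ if } r_i<r_i',\qquad
c_{i-1}=0\ \text{ if } r_i>r_i'.
\]
If $r=r'$, there are $p^3$ solutions, so $\End_O(H_j[p])=O/p$. If $r$ and $r'$
differ in exactly one place, then all $c_i$ vanish. Hence there are no non-zero
$O$-linear maps between $H_1[p]$ and $H_2[p]$ in either direction.
\end{proof}

We recall Grothendieck--Messing theory \cite[V.1.6]{Messing} in the form that we
need. Let $R'\to R$ be a square-zero extension of artinian rings and let $G$ be
an $O$-group of rank $h$ over $R$. The value of its contravariant Dieudonn\'e
crystal on $R'$ is a sum $\bigoplus_i\DD(G)_i$ of free modules of rank $h$.
Liftings of the $O$-group $G$ to $R'$ correspond to liftings of the direct
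summands $\omega_{G,i}\subset\DD(G)_i\otimes_{R'}R$ to direct summands of
$\DD(G)_i$. A homomorphism lifts if and only if it respects the lifted summands.
Consequently, the deformation space of an $O$-group over $\Omega$ is formally
smooth over $W(\Omega)$ of relative dimension $\sum_ir_i(h-r_i)$. In particular,
$O$-groups of rank one deform uniquely.

The next lemma is a special case of Moonen's lifting of the slope filtration
\cite[\S2.1]{Moonen}.

\begin{lem}\label{lem:filtration}
Every deformation $\wt G$ of the $O$-group $H_1\times H_2$ sits in an exact
sequence of $O$-groups $0\to\wt H_1\to\wt G\to\wt H_2\to0$ that lifts the evident
one. The same holds for $H_1'\times H_2'$.
\end{lem}
\begin{proof}
Let $\wt H_j$ be the unique deformation of $H_j$. We lift the inclusion of $H_1$
and the projection to $H_2$ along successive square-zero extensions. The map
$\DD(\wt G)_i\to\DD(\wt H_1)_i$ respects the summands because
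$\omega_{\wt H_1,i}=\DD(\wt H_1)_i$ for $i=0,1$, and $\omega_{\wt G,2}=0$. The
map $\DD(\wt H_2)_i\to\DD(\wt G)_i$ respects them because
$\omega_{\wt G,0}=\DD(\wt G)_0$, and $\omega_{\wt H_2,i}=0$ for $i=1,2$. So both
maps lift. Their composition is zero by rigidity, and exactness can be checked on
the closed fiber. For $H_1'\times H_2'$, shift the indices.
\end{proof}

We now come to the source of the obstruction. Comparing finite flat groups
through their discriminants is a method of Tate~\cite{Tate}, developed
systematically by Fargues~\cite{Fargues}.

\begin{lem}\label{lem:vanishing}
Let $V$ be a complete discrete valuation ring of characteristic zero with residue
field $\Omega$. Let $H$ and $H'$ be $O$-groups of rank one over $V$ that have
different types and satisfy $\dim H\geq\dim H'$. Then, for every $m$, each
$O$-linear homomorphism $\psi\colon H[p^m]\to H'[p^m]$ is zero.
\end{lem}
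\begin{proof}
Suppose that $\psi\neq0$. By flatness, $\psi$ is non-zero on the geometric
generic fiber. There $H[p^m]$ is free of rank one over $O/p^m$, so the kernel is
$H[p^a]$ for some $a<m$. By flatness again, $\psi$ factors through
$H[p^m]/H[p^a]\cong H[p^{m-a}]$. Restricting to the $p$-torsion, we obtain an
$O$-linear homomorphism $\psi_1\colon H[p]\to H'[p]$ that is an isomorphism on
generic fibers.

Thus $\sO(H'[p])\subset\sO(H[p])$ is an inclusion of free $V$-algebras of rank
$p^3$. Their discriminant ideals are generated by $p^{p^3\dim H'}$ and
$p^{p^3\dim H}$ \cite[\S2.2, Prop.~2]{Tate}. The first ideal is the second
multiplied by the square of the determinant of the inclusion. Since
$\dim H\geq\dim H'$, this determinant is a unit. So $\psi_1$ is an $O$-linear
isomorphism. But the type of $H$ can be read off from the cotangent space of the
closed fiber of $H[p]$, and the two types are different.
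\end{proof}

\section{Endomorphisms at closed and generic points}\label{sec:curve}
Choose a totally real cubic field in which $p$ is inert. To find one, take a
monic cubic $f\in\Z[x]$ that is irreducible modulo $p$ and adjoin a root of
$f-pnx$ for a large integer $n$. Let $L$ be its compositum with an imaginary
quadratic field in which $p$ splits. Then $L$ is a CM field of degree six and
$pO_L=\fp\overline{\fp}$. We identify the completion of $O_L$ at $\fp$ with $O$.
If $O_L$ acts on an abelian scheme $B$, then
$B[p^\infty]=B[\fp^\infty]\times B[\overline{\fp}^\infty]$, and $O$ acts on the
first factor.

Fix integers $d\geq1$ and $\ell\geq3$ prime to $p$. Let $\mathcal{M}$ be the
moduli scheme over $W(k)$ of abelian schemes $B$ of relative dimension six with
\begin{enumerate}
\item an action of $O_L$ such that the $\tau_0$-, $\tau_1$- and
  $\tau_2$-eigenspaces of $\omega_B$ have ranks $2$, $1$ and $0$;
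\item a polarization of degree $d$ whose Rosati involution induces complex
  conjugation on $O_L$; and
\item a full level $\ell$ structure.
\end{enumerate}
It is locally of finite type over $W(k)$. The polarization identifies
$B[\overline{\fp}^\infty]$ with the dual of $G=B[\fp^\infty]$. By the Serre--Tate
theorem \cite[Thm.~1.2.1]{KatzST}, deforming an abelian variety is equivalent to
deforming its $p$-divisible group. So the completion of $\mathcal{M}$ at a point
$x\in\mathcal{M}(k)$ pro-represents the deformation functor of the $O$-group
$G_x$. This group has rank two and type $(2,1,0)$. Hence $\mathcal{M}$ is smooth
over $W(k)$ of relative dimension one.

\begin{lem}\label{lem:curve}
For a suitable $d$, there is a non-empty connected affine open subscheme
$C\subset\mathcal{M}_k$ over which every geometric fiber of $G$ is isomorphic to
$H_1\times H_2$.
\end{lem}
\begin{proof}
Embed $\overline{\Q}$ into an algebraic closure of $W(k)[1/p]$. The embeddings of
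$L$ are then the $\tau_i$ and their complex conjugates $\overline{\tau}_i$. For
$\Sigma\subset\Z/3$, let $B_\Sigma$ be an abelian threefold over $\overline{\Q}$
with complex multiplication by $O_L$ and CM type
$\{\tau_i:i\in\Sigma\}\cup\{\overline{\tau}_i:i\notin\Sigma\}$. It has a
polarization that induces complex conjugation on $O_L$. The $p$-primary part of
its kernel is of the form $B_\Sigma[\fp^a\overline{\fp}^b]$, and $a=b$ by
self-duality. Dividing by $p^a$, we may assume that the degree is prime to $p$.

Abelian varieties with complex multiplication have potentially good reduction
\cite[Thm.~6]{ST}. The $\fp$-divisible group of the reduction of $B_\Sigma$ has
rank one, and its type is the indicator function of $\Sigma$. So the reduction of
$B_{\{0,1\}}\times B_{\{0\}}$ defines, for some $d$, a point of $\mathcal{M}(k)$
at which $G$ is not isoclinic. The non-isoclinic locus is open by Grothendieck's
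specialization theorem \cite[Thm.~2.3.1]{KatzSlope}. Now apply
Lemma~\ref{lem:ordinary}\eqref{ord:split}.
\end{proof}

We fix such a curve $C$ and let $B\to C$ be the universal abelian scheme. The
decomposition $H_1\times H_2$ of a geometric fiber of $G$ is its slope
decomposition, so it is preserved by all endomorphisms.

\begin{prop}\label{prop:closed}
Let $x\in C(k)$. Every $O_L$-linear endomorphism of $B_x[p]$ that vanishes on
$B_x[\overline{\fp}]$ is the restriction of an $O_L$-linear endomorphism of
$B_x$.
\end{prop}
\begin{proof}
Regard $O\times O=\End_O(G_x)$ as a subset of $\End(B_x[p^\infty])$, acting by
zero on $B_x[\overline{\fp}^\infty]$. By
Lemma~\ref{lem:ordinary}\eqref{ord:end}, it suffices to show that $O\times O$ is
contained in $\mathcal{E}=\End_{O_L}(B_x)\otimes\Z_p$.

Choose a model of $B_x$ and its $O_L$-action over a finite field $\FF_q$. Its
Frobenius endomorphism $\pi$ lies in $\mathcal{E}$. It has degree $q^2$ on $H_1$
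and degree $q$ on $H_2$, so it acts on them by distinct elements of $O$. Hence
the algebra generated by $\pi$ and $L\otimes\Q_p$ contains $O\times O$. Finally,
$\End(B_x[p^\infty])/\mathcal{E}$ is torsion free, since an endomorphism of $B_x$
that kills $B_x[p]$ is divisible by $p$.
\end{proof}

\begin{prop}\label{prop:generic}
Let $\Omega$ be an algebraically closed extension of $k(C)$. Every $O_L$-linear
endomorphism $f$ of $B_\Omega$ acts on $H_1$ and $H_2$ by the same element of
$O$.
\end{prop}
\begin{proof}
The endomorphism $f$ is defined over a finite extension of $k(C)$. Complete this
extension at a place above a point $x\in C(k)$. We obtain an injective local
homomorphism of $k$-algebras $\widehat{\sO}_{C,x}\to R=k[[u]]$, and $f$ extends
to $B_R$ by the N\'eron property. By Lemma~\ref{lem:filtration} there is an exact
sequence
\[
0\to H_1\to G_R\xrightarrow{\ \rho\ }H_2\to0,
\]
whose outer terms are constant because groups of rank one deform uniquely. By
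rigidity, $f$ preserves this sequence and acts on $H_1$ and $H_2$ by elements
$a_1,a_2\in O$. Comparing slopes, we see that these are the two elements in the
statement.

Suppose that $a_1-a_2$ is non-zero, of valuation $n$. The map $f-a_2$ sends $G_R$
into $H_1$, and
\[
\theta=(f-a_2,\rho)\colon G_R\to H_1\times H_2
\]
is an $O$-linear isogeny with kernel $H_1[p^n]$. Let $q=p^{3n}$. On the geometric
generic fiber, the kernel of $p^n\theta$ is $H_1[p^{2n}]\times H_2[p^n]$.
By~\eqref{eq:rankone}, this is also the kernel there of the iterated Frobenius
$G_R\to G_R^{(q)}$. Both kernels are finite and flat over $R$, so they coincide.
Hence the $O$-group $G_R^{(q)}$ is isomorphic to the constant group
$H_1\times H_2$.

The $q$-th power map of $R$ is the composition of the $k$-linear map
$u\mapsto u^q$ with an automorphism induced from $k$. It follows that the
pull-back of $G_R$ along $u\mapsto u^q$ is constant, and so is the trivial
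deformation of $G_x$. Its classifying map $\widehat{\sO}_{C,x}\to R\to R$
therefore factors through $k$. This is absurd, since the map is injective and $C$
is a curve.
\end{proof}

\section{An extension that splits at all closed points}\label{sec:extension}
Over an algebraic closure of $k(C)$, let $\epsilon$ be the idempotent
endomorphism of
\[
B[p]=H_1[p]\times H_2[p]\times B[\overline{\fp}]
\]
that projects onto $H_2[p]$. It spreads out to an endomorphism of $B_S[p]$, where
$S$ is a smooth connected affine curve with a dominant morphism $S\to C$. This
endomorphism is $O_L$-linear and vanishes on $B_S[\overline{\fp}]$, because that
is so generically. From now on we write $B$ for $B_S$, and we put $B'=B^{(p)}$.

Let $A$ be the quotient of $B'\times_SB$ by the finite flat subgroup
$\{(-F\epsilon(b),b):b\in B[p]\}$. It is an abelian scheme of relative dimension
twelve with an action of $O_L$. Let $i\colon B'\to A$ and $j\colon B\to A$ be
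induced by the two inclusions, and let $\rho\colon A\to B$ be induced by
$(b',b)\mapsto pb$. We obtain an $O_L$-linear exact sequence
\begin{equation}\label{eq:ext}
0\to B'\xrightarrow{\ i\ }A\xrightarrow{\ \rho\ }B\to0,
\end{equation}
together with the identities
\begin{equation}\label{eq:j}
\rho j=p,\qquad j|_{B[p]}=iF\epsilon.
\end{equation}

\begin{prop}\label{prop:split}
The fiber of~\eqref{eq:ext} at any point $x\in S(k)$ has an $O_L$-linear
splitting.
\end{prop}
\begin{proof}
By Proposition~\ref{prop:closed}, $\epsilon_x$ is the restriction of some
$f\in\End_{O_L}(B_x)$. By~\eqref{eq:j}, the homomorphism $j-iFf$ kills $B_x[p]$.
So it equals $ps$ for an $O_L$-linear homomorphism $s\colon B_x\to A_x$. Then
$p\rho s=\rho j=p$, whence $\rho s=1$.
\end{proof}

\begin{prop}\label{prop:nolift}
Let $V$ be a complete discrete valuation ring of characteristic zero whose
residue field $\Omega$ is an algebraically closed extension of $k(S)$. Then the
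fiber of~\eqref{eq:ext} over $\Omega$ is not the reduction of an $O_L$-linear
exact sequence of abelian schemes over $V$.
\end{prop}
\begin{proof}
Suppose that
$0\to\wt B'\to\wt A\xrightarrow{\wt\rho}\wt B\to0$ is such a sequence. By
Poincar\'e reducibility on the generic fiber and the N\'eron property, there is
an element $s_0\in\Hom(\wt B,\wt A)\otimes\Q$ with $\wt\rho s_0=1$. If
$\sum_\alpha y_\alpha\otimes z_\alpha\in L\otimes_\Q L$ is the separability
idempotent, then $\sum_\alpha y_\alpha s_0z_\alpha$ has the same property and is
$L$-linear. Clearing denominators, we find an $O_L$-linear homomorphism
$\wt s\colon\wt B\to\wt A$ such that $\wt\rho\,\wt s=N$ is a positive integer
divisible by $p$. Let $m\geq1$ be the $p$-adic valuation of $N$.

Put $\wt G=\wt B[\fp^\infty]$ and $\wt G'=\wt B'[\fp^\infty]$. The homomorphism
$\wt s$ maps $\wt B[N]$ into $\wt B'$, and so induces an $O$-linear homomorphism
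\[
\wt\psi\colon\wt G[p^m]\to\wt G'[p^m].
\]
By Lemma~\ref{lem:filtration}, $\wt G$ is an extension of $\wt H_2$ by $\wt H_1$,
and $\wt G'$ is an extension of $\wt H_2'$ by $\wt H_1'$. These four groups have
pairwise different types. The groups $\wt H_1$ and $\wt H_1'$ have dimension two,
and $\wt H_2$ and $\wt H_2'$ have dimension one. We apply
Lemma~\ref{lem:vanishing} three times.
\begin{enumerate}
\item The induced map $\wt H_1[p^m]\to\wt H_2'[p^m]$ is zero. So $\wt\psi$
  respects the filtrations.
\item The induced map $\wt H_1[p^m]\to\wt H_1'[p^m]$ is zero.
\item The induced map $\wt H_2[p^m]\to\wt H_2'[p^m]$ is zero.
\end{enumerate}

Let $s$ and $\psi$ be the reductions of $\wt s$ and $\wt\psi$. Since
$\rho s=N=\rho\circ(N/p)j$, we have
\[
s=(N/p)j+ig
\]
for an $O_L$-linear homomorphism $g\colon B_\Omega\to B'_\Omega$. As $g$
preserves slopes, \eqref{eq:hom} shows that it is given by $b_1F$ on $H_1$ and by
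$b_2F$ on $H_2$, for some $b_1,b_2\in O$. By~\eqref{eq:j}, we have
$\psi=F\epsilon\circ(N/p)+g$. The definition of $\epsilon$ now gives
\[
\psi=b_1F\ \text{ on }H_1[p^m],\qquad
\psi=(N/p+b_2)F\ \text{ on }H_2[p^m].
\]
Both maps vanish, by (2) and (3). A homomorphism of $p$-divisible groups that
kills the $p^m$-torsion is divisible by $p^m$. Using~\eqref{eq:hom} again, we
obtain
\[
b_1\equiv0,\qquad b_2\equiv-N/p\pmod{p^m}.
\]
Since $N/p$ has valuation $m-1$, we conclude that $b_1\neq b_2$.

Let $\Ver\colon B'_\Omega\to B_\Omega$ be the Verschiebung. Then $\Ver\circ g$ is
an $O_L$-linear endomorphism of $B_\Omega$ that acts on $H_1$ by $pb_1$ and on
$H_2$ by $pb_2$. This contradicts Proposition~\ref{prop:generic}.
\end{proof}

\section{Liftings of blow-ups}\label{sec:blowups}
In this section $V$ is a complete discrete valuation ring of characteristic zero
whose residue field $\Omega$ is an algebraically closed extension of $k$. We
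write $V_n=V/\fm_V^n$. The infinitesimal part of the following lemma is well
known; see~\cite{LS,AZ}.

\begin{lem}\label{lem:blowdown}
Let $Y$ be an abelian variety over $\Omega$ and let $Z\subset Y$ be a smooth
closed subscheme whose components have codimension at least two. Let
$\pi\colon X\to Y$ be the blow-up along $Z$. If $X$ is the closed fiber of a
smooth proper algebraic space $\mathcal{X}$ over $V$, then $Y$ lifts to an
abelian scheme over $V$, and $Z$ lifts to a closed subscheme of it that is smooth
over $V$.
\end{lem}
\begin{proof}
Each $X_n=\mathcal{X}\otimes_VV_n$ is a scheme with underlying space $|X|$. Let
$\mathcal{F}$ be a sheaf of flat $V_n$-modules on $|X|$ such that
$R^1\pi_*(\mathcal{F}\otimes\Omega)=0$. Induction on $n$ shows that
$\pi_*\mathcal{F}$ is flat over $V_n$ and that its formation commutes with
reduction modulo powers of $\fm_V$. We use this three times.

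First, $R\pi_*\sO_X=\sO_Y$. So the $Y_n=(|Y|,\pi_*\sO_{X_n})$ form a compatible
system of flat deformations of $Y$.

Second, let $D=\coprod_jD_j$ be the exceptional divisor. All cohomology of
$\sO_D(D)$ vanishes, so the $D_j$ deform uniquely to relative Cartier divisors
$D_{j,n}\subset X_n$. Let $D_n$ be their union. Since $R\pi_*\sO_D=\sO_Z$, the
sheaf $\pi_*\sO_{D_n}$ is flat over $V_n$, and it is a quotient of $\sO_{Y_n}$ by
Nakayama's lemma. This gives compatible flat deformations $Z_n\subset Y_n$ of
$Z$.

Third, we produce an ample line bundle. The space $\mathcal{X}$ is regular,
integral and separated. It is therefore a scheme near its points of codimension
one \cite[Tag~0ADD]{Stacks}. Choose an affine open $U\subset\mathcal{X}$ that
contains the generic point of $X$, and generators $f_1,\dots,f_r$ of the
$V$-algebra $\sO(U)$. Let $\Delta$ be an effective Cartier divisor, supported on
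$\mathcal{X}\setminus U$, that bounds their poles. The sections
$1,f_1,\dots,f_r$ of $\sO(\Delta)|_X$ embed $U\cap X$, so this line bundle is
big. Write
\[
\sO(\Delta)|_X=\pi^*\mathcal{L}\otimes\sO\bigl(\textstyle\sum_jm_jD_j\bigr).
\]
The sections of its $e$-th power inject into
$H^0(Y\setminus Z,\mathcal{L}^e)=H^0(Y,\mathcal{L}^e)$. So $\mathcal{L}$ is big,
and hence ample, as $Y$ is an abelian variety. The line bundles
$\sO(\Delta)|_{X_n}\otimes\sO(-\sum_jm_jD_{j,n})$ lift $\pi^*\mathcal{L}$. Their
direct images are thus compatible line bundles on the $Y_n$ that lift
$\mathcal{L}$.

By Grothendieck's existence theorem \cite[III.5.4.5, 5.1.8]{EGA}, the system
$(Y_n,Z_n)$ comes from a projective $V$-scheme and a closed subscheme. Both are
smooth over $V$. The origin of $Y$ lifts to a section. Finally, a smooth
projective $V$-scheme with a section, whose closed fiber is an abelian variety,
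is an abelian scheme \cite[Thm.~6.14]{GIT}.
\end{proof}

Fix a $\Z$-basis $\alpha_1=1,\alpha_2,\dots,\alpha_6$ of $O_L$. Also fix an
elliptic curve $E$ over $W(k)$ with nine pairwise disjoint sections
$t_0,\dots,t_8$.

\begin{defn}\label{def:X}
Let $A$ be an abelian scheme of positive relative dimension over a $W(k)$-scheme,
with an action of $O_L$, and let $B'\subset A$ be an $O_L$-stable abelian
subscheme. Define abelian subschemes of $A\times A$ by
\[
Z_0=0\times A,\quad Z_j=\text{the graph of }\alpha_j\ \ (1\leq j\leq6),\quad
Z_7=A\times0,\quad Z_8=B'\times0.
\]
We let $X(A,B')$ be the blow-up of $A\times A\times E$ along
$\coprod_{j=0}^8Z_j\times\{t_j\}$.
\end{defn}

The center is smooth over the base. Hence $X(A,B')$ is smooth and proper with
geometrically connected fibers, and its formation commutes with base change. It
is projective if $A$ is.

\begin{prop}\label{prop:encode}
Let $(A,B')$ be as in Definition~\ref{def:X}, over $\Omega$. If $X(A,B')$ is the
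closed fiber of a smooth proper algebraic space over $V$, then
$0\to B'\to A\to A/B'\to0$ is the reduction of an $O_L$-linear exact sequence of
abelian schemes over $V$.
\end{prop}
\begin{proof}
By Lemma~\ref{lem:blowdown}, $A\times A\times E$ lifts to an abelian scheme
$\wt Y$ that contains smooth liftings of the $Z_j\times\{t_j\}$. Each of these
has a section through $(0,0,t_j)$. Translating, we obtain smooth closed
subschemes $\wt Z_j\subset\wt Y$ that contain the zero section and lift
$Z_j\times0$. They are abelian subschemes
\cite[Thm.~6.14, Cor.~6.4]{GIT}.

The sum map $\wt Z_7\times\wt Z_0\to\wt Y$ is a closed immersion, since it is one
on the closed fiber. By rigidity, every $\wt Z_j$ maps to zero in the quotient of
$\wt Y$ by its image. Thus $\wt Z_j\subset\wt Z_7\times\wt Z_0$ for all $j$.

For $1\leq j\leq6$, the projection $\wt Z_j\to\wt Z_7$ is an isomorphism, as it
is one on the closed fiber. So $\wt Z_j$ is the graph of a homomorphism
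$\wt Z_7\to\wt Z_0$ that lifts $\alpha_j$. For $j=1$ this is an isomorphism, by
which we identify both sides with a single abelian scheme $\wt A$. The image of
the injective ring homomorphism $\End(\wt A)\to\End(A)$ then contains every
$\alpha_j$. Hence the action of $O_L$ lifts to $\wt A$.

By rigidity, the projection $\wt Z_8\to\wt Z_0$ is zero. So $\wt B'=\wt Z_8$ is
an abelian subscheme of $\wt A$ that lifts $B'$. For $\alpha\in O_L$, the
composition $\wt B'\xrightarrow{\alpha}\wt A\to\wt A/\wt B'$ is zero, again by
rigidity. Thus $\wt B'$ is $O_L$-stable.
\end{proof}

\section{Proof of Main Theorem}\label{sec:mainthm}
It remains to put the pieces together.

\begin{proof}[Proof of Main Theorem]
For~\eqref{main:example}, let $S$ and $B'\subset A$ be as in
Section~\ref{sec:extension}, and let $X=X(A,B')$. An abelian scheme over a smooth
affine curve is projective. So $X\to S$ is smooth and projective, with
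geometrically connected fibers of dimension $25$.

Let $x\in S(k)$. By Proposition~\ref{prop:split}, we have
$X_x\cong X(B_x'\times B_x,B_x'\times0)$. Since $\mathcal{M}$ is smooth over
$W(k)$, the abelian variety $B_x$ lifts, with its $O_L$-action, to a projective
abelian scheme $\wt B$ over $W(k)$. The base change $\wt B'$ of $\wt B$ along
$\sigma$ lifts $B_x'=B_x^{(p)}$ with its $O_L$-action. Hence
$X(\wt B'\times\wt B,\wt B'\times0)$ is a smooth projective lifting of $X_x$ over
$W(k)$.

If the geometric generic fiber of $X$ lifted, then Proposition~\ref{prop:encode}
would give an $O_L$-linear lifting of a geometric generic fiber
of~\eqref{eq:ext}. Proposition~\ref{prop:nolift} excludes this.

For~\eqref{main:formal}, Theorem~\ref{thm:semicont} gives an integer $n$ such
that $\{\nu=\infty\}=\{\nu>n\}$, and shows that this set is closed. By
Lemma~\ref{lem:nu-infinite}, it is the set of points whose geometric fiber lifts
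formally. A geometric fiber with a deformation over an artinian local ring in
which $p^n\neq0$ has $\nu>n$, and so lifts formally.
\end{proof}

\begin{rem}\label{rem:split-family}
The family $X(B'\times_SB,B'\times0)\to S$ has the same closed fibers as
$X\to S$, up to isomorphism. The argument above shows that \emph{all} of its
geometric fibers lift. So the isomorphism classes of the closed fibers do not
determine whether the geometric generic fiber lifts.
\end{rem}

\section{Comparison with other results}\label{sec:comparison}

\subsection{Liftings modulo $p^2$}
Zdanowicz's theorem~\cite{Zda} concerns liftings to $W_2$ and allows singular
fibers. It rests on the behavior of a single obstruction class under base change.
Part~\eqref{main:formal} of the Main Theorem concerns smooth fibers, but involves
obstructions of all orders and allows arbitrary ramification. Neither result
contains the other.

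\subsection{Algebraic moduli}
If the fibers of a family are projective and have $H^2(\sO)=0$, or if their
canonical bundles are ample or anti-ample, then every formal lifting is
algebraizable. In these cases part~\eqref{main:formal} shows that the liftable
locus is closed, as one also sees from the stack of polarized varieties. The
results on generization in~\cite{Artin,HR} start from a family over a base of
finite type that is formally smooth at a point. Such a family need not exist
here, which is why Section~\ref{sec:formal} works with hulls directly.

\subsection{Other obstructions to lifting}
Some obstructions to lifting are constant in connected smooth proper families. An
example is the obstruction that Hu and Zhang~\cite{HZ} extract from the
$\ell$-adic cohomology ring. Others, such as those in~\cite{AZ}, already rule out
formal liftings. By the Main Theorem, no obstruction of either kind applies to
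the generic fiber of our family.

Formal liftings of abelian varieties with endomorphisms that fail to be
algebraizable are studied by Chai, Conrad and Oort~\cite{CCO}. A basic
obstruction there comes from the action on the Lie algebra. The isomorphism type
of that action is constant in our family. What changes at the generic point is
the group of endomorphisms available for splitting the extension.

\appendix
\section{Hulls in families}\label{app:hulls}
Here we carry out Schlessinger's construction of a hull
\cite[proof of Thm.~2.11]{Schl} for all fibers of a family at once.

\begin{prop}\label{prop:hulls}
Let $\Lambda$ be a $p$-adically complete noetherian ring, let
$\Lambda_0=\Lambda/p$, and let $X$ be a smooth proper $\Lambda_0$-scheme with
relative tangent bundle $T$. Assume that $H^i(X,T)$ is free for all $i$, and let
$d$ be the rank of $H^1(X,T)$. Then there is an ideal $J$ of
$P=\Lambda[[t_1,\dots,t_d]]$ with the following property. For every algebraically
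closed field $\kappa$ of characteristic $p$ and every homomorphism
$\Lambda\to W(\kappa)$, we have $R_{X_\kappa}\cong P'/JP'$, where
$P'=W(\kappa)[[t_1,\dots,t_d]]$.
\end{prop}
\begin{proof}
By freeness, $H^i(X,T\otimes M)=H^i(X,T)\otimes M$ for every $\Lambda_0$-module
$M$. Choose bases $(\theta_i)$ of $H^1(X,T)$ and $(\xi_j)$ of $H^2(X,T)$. Put
$I=(p,t_1,\dots,t_d)$ and $J_1=(p)+(t_1,\dots,t_d)^2$. Let $X_1$ be the
deformation of $X$ over $P/J_1$ with class $\sum_i\theta_i\otimes t_i$.

Suppose that $J_n\subset I$ and a deformation $X_n$ over $P/J_n$ have been
constructed. The obstruction to lifting $X_n$ to $P/IJ_n$ has the form
\[
\textstyle\sum_j\xi_j\otimes f_{n,j}\in H^2(X,T)\otimes J_n/IJ_n,
\qquad f_{n,j}\in J_n.
\]
Let $J_{n+1}=IJ_n+(f_{n,j})_j$, and choose a lifting $X_{n+1}$ of $X_n$ to
$P/J_{n+1}$. Note that $J_n\supset I^{n-1}J_1\supset I^{n+1}$.

We claim that $J_n=J_{n+1}+I^{n-1}J_1$. This is clear for $n=1$. For $n\geq2$,
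functoriality of obstructions gives $f_{n,j}\equiv f_{n-1,j}$ modulo $IJ_{n-1}$.
Hence, by induction,
\[
J_n=IJ_{n-1}+(f_{n,j})_j=IJ_n+I^{n-1}J_1+(f_{n,j})_j=J_{n+1}+I^{n-1}J_1.
\]
Let $J=\bigcap_nJ_n$. Since $P$ is $I$-adically complete, successive
approximation gives $J_n=J+I^{n-1}J_1$.

Now let $\Lambda\to W(\kappa)$ be given. Put $J_n'=J_nP'$, and let $\fm=IP'$ be
the maximal ideal of $P'$. The pull-back of $X_1$ to $P'/J_1'$ is the universal
first-order deformation of $X_\kappa$. The obstruction to lifting the pull-back
of $X_n$ to $P'/\fm J_n'$ is the image of $\sum_j\xi_j\otimes f_{n,j}$, and the
$\xi_j$ map to a basis of $H^2(X_\kappa,T)$. So $J_{n+1}'$ is the smallest ideal
between $\fm J_n'$ and $J_n'$ modulo which this pull-back lifts. These are the
ideals of Schlessinger's construction, and thus
$R_{X_\kappa}\cong P'/\bigcap_nJ_n'$. Finally, $J_n'=JP'+\fm^{n-1}J_1'$, so
$\bigcap_nJ_n'=JP'$ by Krull's intersection theorem.
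\end{proof}

\begin{thebibliography}{MFK94}

\bibitem[AZ17]{AZ}
P.~Achinger and M.~Zdanowicz, \emph{Some elementary examples of non-liftable
varieties}, Proc. Amer. Math. Soc. \textbf{145} (2017), 4717--4729.

\bibitem[Art69]{Artin}
M.~Artin, \emph{Algebraization of formal moduli. I}, Global Analysis (Papers in
Honor of K.~Kodaira), Univ. Tokyo Press, 1969, pp.~21--71.

\bibitem[CCO14]{CCO}
C.-L. Chai, B.~Conrad, and F.~Oort, \emph{Complex multiplication and lifting
problems}, Math. Surveys Monogr., vol.~195, Amer. Math. Soc., 2014.

\bibitem[DdB21]{vDdB}
R.~van Dobben de Bruyn, \emph{A variety that cannot be dominated by one that
lifts}, Duke Math. J. \textbf{170} (2021), 1251--1289.

\bibitem[EGA]{EGA}
A.~Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique}, Publ. Math.
IH\'ES \textbf{4, 8, 11, 17, 20, 24, 28, 32} (1960--1967).

\bibitem[Far10]{Fargues}
L.~Fargues, \emph{La filtration de Harder--Narasimhan des sch\'emas en groupes
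finis et plats}, J. Reine Angew. Math. \textbf{645} (2010), 1--39.

\bibitem[HR19]{HR}
J.~Hall and D.~Rydh, \emph{Artin's criteria for algebraicity revisited}, Algebra
Number Theory \textbf{13} (2019), 749--796.

\bibitem[HZ26]{HZ}
R.~Hu and S.~Zhang, \emph{Non-liftable varieties via \'etale cohomology rings},
preprint, 2026, arXiv:2607.18588.

\bibitem[Kat79]{KatzSlope}
N.~Katz, \emph{Slope filtration of $F$-crystals}, Ast\'erisque \textbf{63}
(1979), 113--163.

\bibitem[Kat81]{KatzST}
N.~Katz, \emph{Serre--Tate local moduli}, Surfaces alg\'ebriques, Lecture Notes
in Math., vol.~868, Springer, 1981, pp.~138--202.

\bibitem[LS14]{LS}
C.~Liedtke and M.~Satriano, \emph{On the birational nature of lifting}, Adv.
Math. \textbf{254} (2014), 118--137.

\bibitem[Mes72]{Messing}
W.~Messing, \emph{The crystals associated to Barsotti--Tate groups: with
applications to abelian schemes}, Lecture Notes in Math., vol.~264, Springer,
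1972.

\bibitem[Moo04]{Moonen}
B.~Moonen, \emph{Serre--Tate theory for moduli spaces of PEL type}, Ann. Sci.
\'Ecole Norm. Sup. (4) \textbf{37} (2004), 223--269.

\bibitem[MFK94]{GIT}
D.~Mumford, J.~Fogarty, and F.~Kirwan, \emph{Geometric invariant theory}, third
ed., Springer, 1994.

\bibitem[Sch68]{Schl}
M.~Schlessinger, \emph{Functors of Artin rings}, Trans. Amer. Math. Soc.
\textbf{130} (1968), 208--222.

\bibitem[Ser61]{Serre}
J.-P. Serre, \emph{Exemples de vari\'et\'es projectives en caract\'eristique $p$
non relevables en caract\'eristique z\'ero}, Proc. Nat. Acad. Sci. U.S.A.
\textbf{47} (1961), 108--109.

\bibitem[ST68]{ST}
J.-P. Serre and J.~Tate, \emph{Good reduction of abelian varieties}, Ann. of
Math. (2) \textbf{88} (1968), 492--517.

\bibitem[SP]{Stacks}
The Stacks Project Authors, \emph{The Stacks project},
\url{https://stacks.math.columbia.edu}.

\bibitem[Tat67]{Tate}
J.~Tate, \emph{$p$-divisible groups}, Proc. Conf. Local Fields (Driebergen,
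1966), Springer, 1967, pp.~158--183.

\bibitem[Voi04]{Voisin}
C.~Voisin, \emph{On the homotopy types of compact K\"ahler and complex projective
manifolds}, Invent. Math. \textbf{157} (2004), 329--343.

\bibitem[Zda18]{Zda}
M.~Zdanowicz, \emph{Liftability of singularities and their Frobenius morphism
modulo $p^2$}, Int. Math. Res. Not. IMRN (2018), no.~14, 4513--4577.

\end{thebibliography}
\end{document}
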